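\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{definition}[lem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sw}{Sw}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Weight-monodromy over ramified covers]{The weight-monodromy conjecture for families over ramified covers of curves}
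\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Take a pure local system with good reduction on a curve over a $p$-adic field. We prove the weight-monodromy conjecture for its cohomology on every finite cover of the curve. We also prove it, at every prime and on every cover, for the symmetric powers of the Dwork sheaves of odd weight.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper proves new cases of the weight-monodromy conjecture in mixed characteristic. They concern the cohomology of curves with arbitrarily bad reduction, with coefficients of arbitrary weight. Let $K$ be a finite extension of $\mathbb{Q}_p$, with ring of integers $\cO$ and residue field $\kappa=\mathbb{F}_q$, and let $\ell\neq p$.

Let $H$ be an $\ell$-adic representation of $G_K$ on which a geometric Frobenius $\Phi$ has $q$-Weil numbers as eigenvalues. Write $H_m$ for the sum of the generalized eigenspaces of weight $m$. The monodromy operator $N$ maps $H_m$ to $H_{m-2}$. We call $H$ \emph{monodromy-pure of weight $w$} if
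\begin{equation}\label{WM}
N^a\colon H_{w+a}\longrightarrow H_{w-a}
\end{equation}
is bijective for all $a\geq 1$. Deligne's conjecture says that $H^w$ of a smooth projective variety has this property.

Counting points at a bad prime gives only the semisimple local factor of a zeta function. Monodromy-purity is what recovers the true factor from it. This is the last step in Scholze's treatment of the modular curve \cite{SchLK}. There the bad reduction comes from a finite cover of a curve with good reduction, and the coefficients are constant, so that the conjecture is classical. Our first result allows any cover and any pure coefficients of good reduction.

Throughout, $C$ is a smooth projective curve over $K$, and $j$ is the inclusion of a dense open subset on which the sheaf at hand is lisse. A lisse $\Ql$-sheaf on an $\cO$-scheme is \emph{pure} if its restriction to the special fibre is pointwise pure in the sense of \cite{WeilII}.

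\begin{thmA}
Let $\cS$ be a smooth projective curve over $\cO$ with geometrically connected fibres, let $D\subset\cS$ be a divisor \'etale over $\cO$, and let $V$ be a lisse sheaf on $\cS\setminus D$, pure of weight $w$. Then for every finite morphism $f\colon C\to\cS_K$, the representation $H^1(C_{\overline K},j_*f^*V)$ is monodromy-pure of weight $w+1$.
\end{thmA}

The cover may be wildly ramified, and its branch points may collide modulo $p$ with each other and with $D$. The hypothesis on $V$ is stable under tensor constructions. For example, the theorem applies to all tensor powers of an irreducible hypergeometric local system whose exponents are rational with denominators prime to $p$, cf.\ \cite[Chapter 8]{KatzRigid}.

Theorem A is deduced from a statement about curves in a base of any dimension.

\begin{thmB}
Let $\cS$ be smooth and quasi-projective over $\cO$, let $D\subset \cS$ be a divisor smooth over $\cO$, and let $V$ be a lisse sheaf on $\cS\setminus D$, pure of weight $w$. Let $f\colon C\to \cS_K$ be a finite morphism such that the closure of $f(C)$ in $\cS$ is proper over $\cO$. For each irreducible component $Z$ of the geometric special fibre of this closure, assume that $Z\not\subset D$, and that $V$ has no nonzero section on any finite cover of $Z\setminus D$ by a normal curve. Then $H^1(C_{\overline K},j_*f^*V)$ is monodromy-pure of weight $w+1$.
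\end{thmB}

For symmetric powers, the coefficients may have bad reduction too. Let $d\geq 3$ be odd. The Dwork family
\[
x_1^d+\dots+x_d^d=u\,x_1\cdots x_d
\]
in $\PP^{d-1}$ has an action of $\Gamma=\{\zeta\in\mu_d^d\mid \prod\zeta_i=1\}$. The $\Gamma$-invariants in its middle cohomology form a local system $V_d$ of rank $d-1$ and weight $d-2$ on $\{u^d\neq d^d\}\subset\A^1$. When $p$ divides $d$, all the points with $u^d=d^d$ have the same reduction, and Theorem A does not apply.

\begin{thmC}
For every prime $p$, every finite morphism $f\colon C\to\PP^1_K$ and every $k\geq 1$, the representation $H^1(C_{\overline K},j_*f^*\Sym^kV_d)$ is monodromy-pure of weight $k(d-2)+1$.
\end{thmC}

For $d=3$ these representations come from Kuga--Sato varieties, including those of noncongruence subgroups. For $d=5$ they are the symmetric power moments of the mirror quintic. The same argument gives the following result, in which finitely many members of the reduced family may be arbitrarily singular.

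\begin{thmD}
Let $d\geq 3$ be odd, and let $F\in\cO[u_0,u_1,x_1,\dots,x_d]$ be bihomogeneous, of degree at least $3$ in $x$. Regard $F=0$ as a family of hypersurfaces over $\PP^1_{\cO}$, with middle cohomology $V$. Assume:
\begin{enumerate}
\item[\rm (i)] Each singular geometric member in characteristic $0$ has just one singular point, an ordinary double point.
\item[\rm (ii)] The general member in characteristic $p$ is smooth, and the geometric monodromy group in characteristic $p$ is $\Sp(V)$.
\end{enumerate}
Then for every finite morphism $f\colon C\to\PP^1_K$ and every $k\geq 1$, the representation $H^1(C_{\overline K},j_*f^*\Sym^kV)$ is monodromy-pure of weight $k(d-2)+1$.
\end{thmD}

In equal characteristic the conjecture goes back to Deligne's theorem \cite[1.8.4]{WeilII}. In mixed characteristic, the known cases include surfaces \cite{RZ}, varieties uniformized by Drinfeld's spaces \cite{Ito}, and complete intersections in toric varieties \cite{SchPerf} and in abelian varieties \cite{Wear}. M.~Saito \cite{Saito} deduced it from the standard conjectures. For congruence covers of the modular curve and the usual coefficients, the conclusion of Theorem A follows from Carayol's theorem \cite{Carayol}. The groups in Theorems A--D occur in varieties of unbounded dimension, and no automorphic description of them is known in general. For related work, see \cite{EK} on local systems on $p$-adic curves and \cite{FSY} on moments of Kloosterman sums.

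The closest antecedent of our method is the local weight-monodromy theorem of Hansen and Zavyalov \cite{HZ}. The tilting step in Section \ref{Affine} follows their idea, which in turn builds on \cite{SchPerf}. It shows that the maps \eqref{WM} are injective for affine complete intersections. We then show that, when the coefficients have no constant part on the special fibre, the maps \eqref{WM} are direct sums of local maps indexed by the points of that fibre. By duality, an injective local map is bijective. Finally, a local map can be computed from any sheaf with the same germ, and the germs needed for Theorems A and B are all supplied by one family of elliptic curves.

These results fall well short of the general conjecture, which is not proved here even for threefolds. A Lefschetz pencil on an arbitrary variety need not satisfy the hypotheses of Theorem B on any model. In particular, its cohomology can have a constant part on the special fibre, and our argument does not control such a part.

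Section \ref{Affine} treats affine varieties, and Section \ref{Local} localizes the monodromy operator. Section \ref{Symmetric} combines the two. Theorems A and B are proved in Section \ref{Good}, and Theorems C and D in Section \ref{Bad}.

{\bf Notation}. Cohomology is taken over an algebraic closure, with coefficients $\Ql$ unless indicated. We omit the Tate twist in $N$. All assertions can be checked after a finite extension of $K$, and we make such extensions freely.

\section{Weights in the cohomology of affine varieties}\label{Affine}

We say that $H$ is \emph{of weight $\leq w$} if its Frobenius eigenvalues are Weil numbers and all the maps \eqref{WM} are injective. This property passes to subrepresentations and to finite-dimensional filtered colimits.

We use Gabber's theorem \cite[\S 5.1]{BB} in the form given in \cite[\S 1.4]{HZ}.

\begin{thm}\label{Gabber}
Let $\mathfrak Y$ be an admissible formal scheme over $\mathbb F_q[[t]]$ whose generic fibre is smooth of pure dimension $n$. Then $P=R\psi\Ql[n]$ is perverse, and the $a$-th graded piece of its monodromy filtration is pure of weight $n+a$.
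\end{thm}

It follows that every Galois-stable perverse subsheaf $B\subset P$ with finite support is of weight $\leq n$. Indeed, for the induced filtration, $\mathrm{gr}_aB$ embeds in $\mathrm{gr}_aP$. Hence $\mathrm{gr}_aB=B_{n+a}$, and $N^a$ is injective on it.

\begin{lem}\label{DoubleCover}
Let $g\in K[x_1,\dots,x_n]$, and let $W\subset\A^{n}\times\mathbb G_m$ be given by $s^2=g(x)$. Then $H^n_c(W)$ is of weight $\leq n$.
\end{lem}

\begin{proof}
For $b\in K^\times$ put $h_0=b/g$ and $h_i=bx_i$ for $1\leq i\leq n$. In the Berkovich space of $W$, consider
\[
X=\{\max|h_i|\leq 1\},\qquad X'=\{\max|h_i|=1\},\qquad \Omega_b=X\setminus X'.
\]
As $b\to 0$, the open sets $\Omega_b$ exhaust $W^{\mathrm{an}}$ and are interleaved with the affinoids $X$. By Huber's comparison theorem \cite{Huber}, $H^n_c(W)$ is the colimit of the $\ell$-adic cohomology groups with compact support of these affinoids. It is therefore also the colimit of the groups $H^n_c(\Omega_b)$, and it suffices to treat one of these. With coefficients $\Z/\ell^\nu$, the complex $R\Gamma_c(\Omega_b)$ is the fibre $R\Gamma(X,X')$ of the restriction map $R\Gamma(X)\to R\Gamma(X')$.

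The affinoid $X$ is finite over the unit polydisc with coordinates $h_0,\dots,h_n$. The functions $T_i=1+ph_i$, $1\leq i\leq n$, make it finite \'etale over a rational subset of the torus $\{|T_i|=1\}$. Let $X_r\to X$ be obtained by extracting $p^r$-th roots of all $T_i$. Let $K_\infty$ be the completion of $K(\varpi^{1/p^\infty})$, for a uniformizer $\varpi$. Its Galois group contains a Frobenius element, and its inertia group surjects onto $\Z_\ell(1)$. So we may restrict all representations to $G_{K_\infty}=G_{\mathbb F_q((t))}$.

Over $K_\infty$, the $X_r$ have an affinoid perfectoid limit $X_\infty$, which is finite \'etale over a rational subset of the perfectoid torus. With primes denoting preimages of $X'$, we have
\[
R\Gamma(X_\infty,X'_\infty)=\varinjlim\nolimits_r R\Gamma(X_r,X'_r),
\]
see \cite[\S 7]{SchPerf}. The maps $X_r\to X$ are finite \'etale of $p$-power degree. Their normalized traces exhibit $R\Gamma(X,X')$ as a direct summand of $R\Gamma(X_\infty,X'_\infty)$, compatibly with $\nu$ and with the Galois action.

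The tilt $X_\infty^\flat$ is finite \'etale over a rational subset of the completed perfection of the torus over $\mathbb F_q((t))$. Rational subsets and finite \'etale covers descend along completed perfection. Hence $X^\flat_\infty$ is the completed perfection of a smooth affinoid $Y$ of dimension $n$ over $\mathbb F_q((t))$, and $X_\infty$ and $Y$ have the same \'etale topos. Put $\mathfrak Y=\mathrm{Spf}\,\cO(Y)^\circ$.

Tilting preserves the ring of power-bounded elements modulo topologically nilpotent ones. For $X_\infty$ this ring is therefore the perfection of the coordinate ring of the special fibre of $\mathfrak Y$. It is integral over $\kappa[h_0,\dots,h_n]$, because each $X_r$ is finite over the polydisc. So the equations $h_0=\dots=h_n=0$ define a finite subset $\Sigma$ of that special fibre, and $X'_\infty$ corresponds to the tube of its complement. Thus
\[
R\Gamma(X_\infty,X'_\infty)=R\Gamma_\Sigma(\mathfrak Y_{\overline\kappa},R\psi\,\Z/\ell^\nu).
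\]
Now pass to $\Ql$-coefficients. In degree $n$, the right-hand side is the largest perverse subsheaf of $R\psi\Ql[n]$ supported on $\Sigma$. It is of weight $\leq n$ by Theorem \ref{Gabber}, and it contains $H^n_c(\Omega_b)$.
\end{proof}

\begin{prop}\label{CI}
Let $U\subset\A^m_K$ be the zero set of polynomials $f_1,\dots,f_c$, with $c\geq 1$. Then $H^{m-c}_c(U)$ is of weight $\leq m-c$.
\end{prop}

\begin{proof}
We use a variant of the Cayley trick. Apply Lemma \ref{DoubleCover} to $g=1-\sum y_if_i(x)$ on $\A^m\times\A^c$. Denote by a superscript $-$ the part of the cohomology on which $s\mapsto-s$ acts by $-1$. This part does not change if we add the locus $s=0$ to $W$.

Having done so, project to $\A^m$. The fibre over a point outside $U$ is an affine space, which contributes nothing to the $-$ part. The preimage of $U$ is $U\times\A^c\times\{\pm1\}$. Hence
\[
H^{m+c}_c(W)^-=H_c^{m-c}(U)(-c),
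\]
and the left-hand side is of weight $\leq m+c$.
\end{proof}

\section{Localization of the monodromy operator}\label{Local}

By a \emph{model} of $C$ we mean a flat projective $\cO$-scheme $\cC$ with generic fibre $C$ and reduced special fibre. A model is normal, and smooth at the generic points of its special fibre. By the reduced fibre theorem \cite{BLR}, any flat projective $\cO$-scheme with generic fibre $C$ becomes a model after a finite extension of $K$ and normalization.

Let $\cF$ be a constructible sheaf on $C$ with no nonzero section of finite support. Then $P=R\psi\cF[1]$ is a perverse sheaf on $\cC_{\overline\kappa}$, and $H^0(\cC_{\overline\kappa},P)=H^1(C,\cF)$. It carries a nilpotent endomorphism $N$ which induces the monodromy operator. The functor $R\psi$ commutes with Verdier duality. For these facts see \cite[\S 4]{Illusie}.

Let $x$ be a closed point of the special fibre, which we may take to be rational, and put
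\[
A_x=H^0(i_x^*P),\qquad B_x=H^0(i_x^!P).
\]
These are the largest quotient and the largest subobject of $P$ supported at $x$. Suppose that $N$ vanishes on a punctured neighbourhood of $x$. Near $x$, the image of $N^a$ is then supported at $x$ for every $a\geq 1$. So $N^a$ factors through a unique map $N^a_x\colon A_x\to B_x$.

\begin{definition}
In this situation, $\cF$ is \emph{pure of weight $w$ at $x$} if the Frobenius eigenvalues on $A_x$ and $B_x$ are Weil numbers and, for all $a\geq 1$, the map
\begin{equation}\label{LocalMap}
N_x^a\colon (A_x)_{w+1+a}\longrightarrow (B_x)_{w+1-a}
\end{equation}
is bijective.
\end{definition}

This condition depends only on the restriction of $\cF$ to $\Spec\cO^h_{\cC,x}[1/p]$. It is stable under direct sums and direct summands. If $M\neq0$ is an unramified representation, pure of weight $w'$, then $\cF$ is pure of weight $w$ at $x$ if and only if $M\otimes\cF$ is pure of weight $w+w'$ at $x$. Finally, let $\pi$ be a finite morphism of models. Since $R\psi$ commutes with $\pi_*$, purity of $\cF$ at all points over $x$ implies purity of $\pi_*\cF$ at $x$.

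\begin{definition}
The sheaf $\cF$ is \emph{admissible of weight $w$} on $\cC$ if there is an open subscheme $\cU\subset\cC$, smooth over $\cO$ and dense in the special fibre, such that $\cF|_{\cU_K}$ extends to a lisse sheaf $\cL$ on $\cU$ which is pure of weight $w$ and satisfies $H^0(\cU_{\overline\kappa},\cL)=0$.
\end{definition}

We may shrink $\cU$ so that $\cU_\kappa$ is affine. Pure lisse sheaves on a normal curve are geometrically semisimple \cite[3.4.1]{WeilII}, so $H^2_c(\cU_{\overline\kappa},\cL)=0$ as well. On $\cU_{\overline\kappa}$ we have $P=\cL[1]$ and $N=0$.

\begin{lem}\label{Localization}
Let $\cF$ be admissible of weight $w$, and put $H=H^1(C,\cF)$. The Frobenius eigenvalues on $H$ are Weil numbers if and only if those on all $A_x$ and $B_x$ are. In that case, for $a\geq 1$, the map $N^a\colon H_{w+1+a}\to H_{w+1-a}$ is isomorphic to the direct sum over $x$ of the maps \eqref{LocalMap}.

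In particular, $H$ is monodromy-pure of weight $w+1$ if and only if $\cF$ is pure of weight $w$ at every $x$.
\end{lem}

\begin{proof}
Only the finitely many points $x$ outside $\cU$ contribute. Let $A$ and $B$ be the sums of the skyscraper sheaves $A_x$ and $B_x$. Let $\iota\colon\cU_{\overline\kappa}\to\cC_{\overline\kappa}$ be the inclusion, an affine morphism.

The kernel $P'$ of $P\to A$ is the quotient of $\iota_!\cL[1]$ by a subobject with finite support. Hence $H^0(P')$ is a quotient of $H^1_c(\cU_{\overline\kappa},\cL)$, and $H^1(P')=H^2_c(\cU_{\overline\kappa},\cL)=0$. Dually, $P/B$ embeds in $R\iota_*\cL[1]$ with cokernel of finite support. We obtain exact sequences
\[
H^1_c(\cU_{\overline\kappa},\cL)\to H\to \bigoplus A_x\to0,\qquad
0\to\bigoplus B_x\to H\to H^1(\cU_{\overline\kappa},\cL).
\]
By \cite[3.3.4, 3.3.5]{WeilII}, $H^1_c(\cU_{\overline\kappa},\cL)$ is mixed with Frobenius weights at most $w+1$, and $H^1(\cU_{\overline\kappa},\cL)$ is mixed with Frobenius weights at least $w+1$. This proves the first assertion, and it gives
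\[
H_{w+1+a}=\bigoplus (A_x)_{w+1+a},\qquad H_{w+1-a}=\bigoplus(B_x)_{w+1-a}.
\]
Finally, the endomorphism $N^a$ of $P$ is the composite $P\to A\to B\to P$, whose middle arrow is $\bigoplus N_x^a$.
\end{proof}

\section{The nearby cycles of symmetric powers}\label{Symmetric}

Let $u$ be the coordinate on $\A^1\subset\PP^1$.

\begin{definition}\label{Lefschetz}
A sheaf $\cV$ on $\A^1_K$ is a \emph{Lefschetz sheaf of weight $n$} if the following hold.
\begin{enumerate}
\item[\rm (a)] For some $g\in K[u,x_1,\dots,x_n]$, the complex $\cV[-n]$ is a direct summand of $R\pi_!\Ql$, where $\pi\colon\{s^2=g\}\to\A^1$ is the projection to $u$.
\item[\rm (b)] We have $\cV=j_*V$ for a lisse sheaf $V\neq0$ with a perfect alternating pairing into $\Ql(-n)$. The local monodromy of $V$ at each point of $\A^1$ is trivial or generated by a transvection.
\item[\rm (c)] After shrinking its domain, $V$ extends to a lisse sheaf on an open subset of $\A^1_\cO$ meeting the special fibre. On the special fibre it is pure of weight $n$, with geometric monodromy group $\Sp(V)$.
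\end{enumerate}
\end{definition}

\begin{prop}\label{SymPure}
Let $\cV=j_*V$ be a Lefschetz sheaf of weight $n$, let $\cC$ be a model, and let $\varphi\colon\cC\to\PP^1_\cO$ be finite. For $k\geq1$, the sheaf $j_*\varphi^*\Sym^kV$ is admissible of weight $kn$. It is pure of weight $kn$ at every $x$ with $\varphi(x)\neq\infty$.
\end{prop}

\begin{proof}
The group $\Sp(V)$ is connected, so it remains the geometric monodromy group on every component of $\cC_{\overline\kappa}$. It has no invariants in $\Sym^kV$. This gives admissibility.

Let $C^\circ=\varphi^{-1}(\A^1_K)$, and let $\cF$ be the extension by zero of $\varphi^*\Sym^k\cV$ from $C^\circ$ to $C$. It is admissible for the same reason. Let $U$ be the $k$-fold fibre power over $C^\circ$ of the pullback of $\{s^2=g\}$. By (a) and the K\"unneth formula, $H^1(C,\cF)$ is a direct summand of $H_c^{kn+1}(U)$.

Embed $C^\circ$ in some $\A^r$. A smooth curve in $\A^r$ is, as a set, the zero locus of $r-1$ polynomials, by the theorem of Ferrand, Szpiro and Mohan Kumar \cite{MK}. So $U$ is the zero set of $r-1+k$ polynomials in $r+k(n+1)$ variables. The difference of these numbers is $kn+1$, and Proposition \ref{CI} shows that $H^1(C,\cF)$ is of weight $\leq kn+1$. By Lemma \ref{Localization}, the maps \eqref{LocalMap} for $\cF$, with $w=kn$, are injective at every $x$.

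Next we check that $\cF$ equals $j_*\varphi^*\Sym^kV$ on $C^\circ$. Let $\tau$ be a transvection. Then $V=V'\oplus V''$, where $V'$ is a Jordan block of size $2$ and $\tau$ is trivial on $V''$. Each $\Sym^iV'$ is a single Jordan block, whose invariant line is the $i$-th power of the invariant line of $V'$. Therefore
\[
(\Sym^kV)^{\tau^e}=\Sym^k(V^\tau)\qquad\text{for all }e\geq1,
\]
which is the required equality of stalks.

Suppose now that $\varphi(x)\neq\infty$. Then $x$ has a neighbourhood whose generic fibre lies in $C^\circ$. On it, $\cF[1]$ is the middle extension of a local system which is self-dual up to the twist by $kn$. Hence $A_x^\vee\cong B_x(kn+1)$. The two sides of \eqref{LocalMap} thus have the same dimension, and the map is bijective.
\end{proof}

\begin{lem}\label{Elliptic}
Let $\cE$ be the first cohomology sheaf of the family of cubics $y^2+xy=x^3+u$. It is a Lefschetz sheaf of weight $1$ for every $p$. It is lisse on $\Spec\cO[u,1/u(1+432u)]$, and its monodromy along $u=0$ is a nontrivial transvection.
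\end{lem}

\begin{proof}
This Weierstrass equation has $c_4=1$ and discriminant $-u(1+432u)$. So all singular fibres are nodal, in every characteristic. This gives (b) and the last sentence. Over $K$ the equation becomes $s^2=x^3+x^2/4+u$, and $\cE[-1]$ is the $-$ part of $R\pi_!\Ql$. This gives (a). In characteristic $p$ the geometric monodromy group is a reductive subgroup of $\SL_2$ containing a transvection. It is therefore $\SL_2$, which gives (c).
\end{proof}

\section{The coefficients: Case of good reduction}\label{Good}

\begin{prop}\label{TamePure}
Let $\cS$ be smooth over $\cO$, let $D\subset\cS$ be a divisor smooth over $\cO$, and let $V$ be a lisse sheaf on $\cS\setminus D$, pure of weight $w$. Let $x$ be a closed point of a model $\cC$. Let $f$ be a morphism from a neighbourhood of $x$ to $\cS$ which sends no component of the special fibre into $D$. Then $j_*f^*V$ is pure of weight $w$ at $x$.
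\end{prop}

\begin{proof}
Put $R=\cO^h_{\cC,x}$, and assume that $x$ is rational.

We first treat the constant sheaf. Choose a finite morphism $\varphi\colon\cC\to\PP^1_\cO$. After enlarging $K$ and composing with an automorphism of $\PP^1_\cO$, we may assume that $\cE$ is lisse at $\varphi(x)\in\A^1(\kappa)$. On $\Spec R$, the sheaf $\varphi^*\cE$ is then an unramified representation, pure of weight $1$. By Proposition \ref{SymPure} it is pure at $x$. Hence $\Ql$ is pure of weight $0$ at $x$. This proves the proposition when $f(x)\notin D$, since $f^*V$ is then an unramified representation on $\Spec R$.

Now let $f(x)\in D$, and let $z$ be a local equation of $D$. We construct a finite morphism $\varphi\colon\cC\to\PP^1_\cO$ such that
\begin{equation}\label{Unit}
\varphi^*u=\epsilon\cdot f^*z\quad\text{near }x,\qquad \epsilon(x)=1.
\end{equation}
The scheme $\{f^*z=0\}$ is quasi-finite over the henselian ring $\cO$ at $x$. So its component through $x$ is finite over $\cO$, and is a Cartier divisor $\Delta$ on $\cC$. Choose an ample line bundle $L$, and a section $\sigma_1$ which vanishes neither at $x$ nor along any component of $\cC_\kappa$. For $e$ large, choose a section $\sigma_0$ of $L^e(-\Delta)$ which generates this bundle at $x$ and at the zeros of $\sigma_1$ in $\cC_\kappa$. The sections $\sigma_0$ and $\sigma_1^e$ of $L^e$ have no common zero. Their quotient is a morphism to $\PP^1_\cO$, which is finite because $L$ is ample. After scaling by a unit of $\cO$, it satisfies \eqref{Unit}.

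Put $I=\prod_{\ell'\neq p}\Z_{\ell'}(1)$ and $\Pi=I\rtimes G_\kappa$. The generic points of $D$ have characteristic $0$. By Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, the restriction of $V$ to $\Spec\cO^h_{\cS,f(x)}[1/z]$ is therefore a representation of $\Pi$, through the tower of prime-to-$p$ roots of $z$. The same holds for $\cE$ and $u$. By \eqref{Unit}, the two towers agree over $R$, since $\epsilon$ has canonical prime-to-$p$ roots in $R$. So $f^*V$ and $\varphi^*\cE$ are, on $\Spec R[1/f^*z]$, representations of the same group $\Pi$.

Restrict to a curve in $\cS_\kappa$ transversal to $D$ at $f(x)$. Deligne's theorem \cite[1.8.4]{WeilII} shows that the representation $V$ of $\Pi$ is monodromy-pure of weight $w$, with respect to the logarithm $N_I$ of the action of $I$. Choose $m$ prime to $p$ such that $mI$ acts unipotently. The representation $\Sym^k\cE$ is a single Jordan block for $N_I$, with weights $0,2,\dots,2k$. Thus the primitive decomposition of $V$, taken with respect to $N_I$ and the grading by Frobenius weights, gives
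\begin{equation}\label{Decomposition}
V\cong\bigoplus_{k\geq 0}M_k\otimes\Sym^k\cE\qquad\text{as representations of }mI\rtimes G_\kappa.
\end{equation}
Here $M_k$ is a representation of $G_\kappa$, pure of weight $w-k$. Up to a twist of weight $0$, it is the part of $\ker N_I$ of weight $w-k$. Frobenius need not be semisimple on $M_k$.

Enlarge $K$, and let $\pi\colon\widetilde\cC\to\cC$ be a finite surjection of models such that $\varphi^*u$ has an $m$-th root on $\widetilde\cC$. Then \eqref{Decomposition} holds on the henselization of $\widetilde\cC$ at each point over $x$, away from $\{f^*z=0\}$. After applying $j_*$, each term is pure of weight $w$ at such a point. For $k\geq1$ this is Proposition \ref{SymPure} for $\varphi\circ\pi$, and for $k=0$ it is the first step. Since $j_*f^*V$ is a direct summand of $\pi_*j_*\pi^*f^*V$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
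Let $\cC$ be the normalization in $C$ of the closure of $f(C)$. After enlarging $K$ it is a model, and $f$ extends to a finite morphism $\cC\to\cS$. The hypotheses on the components $Z$ imply that $j_*f^*V$ is admissible of weight $w$. It is pure at every point by Proposition \ref{TamePure}. Lemma \ref{Localization} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem A]
By tame specialization \cite[XIII, \S 2]{SGA1}, the fundamental groups of the two geometric fibres of $\cS\setminus D$ have the same image in $\mathrm{GL}(V)$. This image is normal in that of $\pi_1(\cS\setminus D)$. The identity component $G^\circ$ of its Zariski closure is reductive by \cite[3.4.1]{WeilII}. So $V=V_0\oplus V_1$, where $G^\circ$ acts trivially on $V_0$ and has no invariants in $V_1$.

Theorem B applies to $V_1$. For $V_0$ we may replace $C$ by a finite cover, because the original cohomology is a direct summand of the new one. Then $f^*V_0$ comes from a representation $M$ of $G_K$. Evaluating at a point which reduces into $\cS\setminus D$, we see that $M$ is unramified and pure of weight $w$, after enlarging $K$. The cohomology is $M\otimes H^1(C)$, and the conjecture holds for $H^1(C)$ by \cite[IX]{SGA7}.
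\end{proof}

\section{The coefficients: Case of bad reduction}\label{Bad}

Fix an odd integer $d\geq 3$. We first show that families of nodal hypersurfaces satisfy conditions (a) and (b) of Definition \ref{Lefschetz}.

\begin{lem}\label{Hypersurface}
Let $F\in K[u][x_1,\dots,x_d]$ be homogeneous of degree $e$ in $x$. Let $\Gamma\subset\mathrm{GL}_d(K)$ be a finite group which fixes $F$ and contains the scalars $\mu_e$. Assume that the family $h\colon Y\to\A^1_K$ of hypersurfaces $F=0$ in $\PP^{d-1}$ is generically smooth, and let $V=(R^{d-2}h_*\Ql)^\Gamma\neq 0$ on the smooth locus. Assume that each singular geometric fibre has only ordinary double points, forming one $\Gamma$-orbit, and that the local monodromy of $V$ there is nontrivial. Then $j_*V(-1)$ satisfies {\rm (a)} and {\rm (b)} with $n=d$.
\end{lem}

\begin{proof}
The pairing is the cup product. Let $Y_0$ be a singular fibre and $Y_\eta$ the geometric generic fibre. By \cite[XV]{SGA7}, the vanishing cycles lie in degree $d-2$ and have rank one at each double point. Also, the monodromy is unipotent, because $d-2$ is odd. Taking $\Gamma$-invariants gives an exact sequence
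\[
0\to H^{d-2}(Y_0)^\Gamma\to V\to Q\to H^{d-1}(Y_0)^\Gamma\to H^{d-1}(Y_\eta)^\Gamma\to0
\]
with $\dim Q\leq1$. The monodromy is nontrivial, so $V\to Q$ is nonzero. It follows that the monodromy is a transvection, with invariants $H^{d-2}(Y_0)^\Gamma$. This proves (b). It also shows that $(R^ih_*\Ql)^\Gamma$ is $j_*V$ for $i=d-2$, is constant of rank one for even $i$ with $0\leq i\leq 2d-4$, and vanishes otherwise.

For (a), take $g=1-F$ and $Z=\{s^2=g\}$. We may regard $F$ as a function on the total space of $\cO_{\PP^{d-1}}(-e)$ which is linear on the fibres. Let $\widetilde Z$ be the double cover $s^2=1-F$ of this total space, over $\A^1$. The map $\widetilde Z\to Z/\mu_e$ is proper. Over each $u$, it contracts two copies of $\PP^{d-1}$ to the points $x=0$, $s=\pm1$, and it is an isomorphism elsewhere.

The fibres of $\widetilde Z\to\A^1\times\PP^{d-1}$ outside $Y$ are affine lines. Over $Y$, the scheme $\widetilde Z$ is two copies of a line bundle, exchanged by $s\mapsto-s$. So the $-$ part of the direct image with compact support of $\Ql$ from $\widetilde Z$ to $\A^1$ is $Rh_*\Ql(-1)[-2]$. We get a triangle
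\[
(R\pi_!\Ql)^{\Gamma,-}\longrightarrow (Rh_*\Ql)^\Gamma(-1)[-2]\longrightarrow \tau^{\geq 2}R\Gamma(\PP^{d-1}),
\]
whose last term is constant on $\A^1$.

In each even degree between $2$ and $2d-2$, the second arrow is a map between constant sheaves of rank one. For general $u$, the fibre $Z_u$ is the Milnor fibre of the isolated weighted homogeneous singularity $F+s^2$. So $H^i_c(Z_u)^-$ vanishes except in the odd degree $i=d$. The maps in even degree are therefore injective, and hence bijective. We conclude that $(R\pi_!\Ql)^{\Gamma,-}=j_*V(-1)[-d]$.
\end{proof}

\begin{proof}[Proof of Theorem D]
The vanishing cycles of the universal hypersurface are conjugate up to sign, and they span the middle cohomology, which is nonzero. So the vanishing cycle of a hypersurface with one ordinary double point is nonzero. By the Picard--Lefschetz formula, the local monodromy at each singular member is nontrivial. Lemma \ref{Hypersurface}, with $\Gamma=\mu_e$, and hypothesis (ii) now show that $j_*V(-1)$ is a Lefschetz sheaf on each of the two standard charts of $\PP^1$.

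Let $\cC$ be the normalization of $\PP^1_\cO$ in $C$, which is a model after enlarging $K$. By Proposition \ref{SymPure}, applied in both charts, $j_*f^*\Sym^kV$ is admissible and is pure at every point. Apply Lemma \ref{Localization}.
\end{proof}

We turn to the Dwork family. We recall from \cite[\S 1]{HST} the following facts in characteristic $0$. The singular fibres over $\A^1$ are those with $u^d=d^d$. Each has one $\Gamma$-orbit of ordinary double points, and the local monodromy of $V_d$ there is a nontrivial transvection. The local monodromy at $\infty$ is unipotent with a single Jordan block. The geometric monodromy group is $\Sp_{d-1}$.

\begin{lem}\label{Dwork}
For every $p$, the sheaf $V_d$ extends to a lisse sheaf on $\mathcal B=\Spec\cO[u,1/(u^d-d^d)]$, pure of weight $d-2$. Its geometric monodromy group on the special fibre is $\Sp_{d-1}$.
\end{lem}

\begin{proof}
Put $y_i=x_i^d$ and $z=\prod x_i$. The quotient of the Dwork hypersurface by $\Gamma$ is the hyperplane section $\sum y_i=uz$ of the projective toric variety $z^d=\prod y_i$. On the open orbit $T=\{\prod y_i=1\}$, this section is $\sum y_i=u$. At a singular point of it all $y_i$ are equal, which forces $u^d=d^d$. Every other orbit is the torus of a coordinate subspace of $\{z=0\}$, and there the section is the sum of the nonzero coordinates. So over $\mathcal B$ the section is transversal to all orbits.

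Its pullback to a projective toric resolution is therefore smooth and projective over $\mathcal B$, and its toric boundary is a relative normal crossings divisor. Over $K$, the sheaf $V_d$ embeds in the cohomology of this smooth family, because a finite quotient of a smooth variety satisfies Poincar\'e duality. As $\mathcal B$ is normal, this proves the first assertion.

If $p\nmid d$, the second assertion follows by tame specialization. Assume $p\mid d$, so that $p$ is odd and $\mathcal B_\kappa=\mathbb G_m$. Let $d'$ be the prime-to-$p$ part of $d$. The section $\infty$ does not meet $\{u^d=d^d\}$. By Abhyankar's lemma, $V_d$ is tame at $\infty$ in characteristic $p$, with a single unipotent Jordan block. The identity component of the geometric monodromy group is semisimple \cite[1.3.9, 3.4.1]{WeilII}. A connected semisimple subgroup of $\Sp_{d-1}$ which contains a regular unipotent element is either $\Sp_{d-1}$ or $\SL_2$ acting through $\Sym^{d-2}$ \cite[11.6]{KatzGKM}. For $d=3$ these agree. For $d\geq5$ we exclude the second case by computing a Swan conductor.

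The part $z=0$ of the quotient family does not depend on $u$. Hence, in the Grothendieck group of lisse sheaves on $\mathcal B$, the direct image with compact support of $\Ql$ under $\sum y_i\colon T\to\A^1$ equals $-[V_d]$ plus geometrically constant terms. Since $\chi_c(\mathbb G_m)=0$, we get in characteristic $p$
\[
\Sw_0(V_d)=-\chi_c(\mathbb G_m,V_d)=\chi_c\bigl(T\setminus\{\textstyle\sum y_i=0\}\bigr)=d'.
\]
For the last equality, map $T\setminus\{\sum y_i=0\}$ to the complement of $d+1$ hyperplanes in general position in $\PP^{d-1}$. That complement has Euler characteristic $(-1)^{d-1}=1$, and the map is the composite of a universal homeomorphism and a $\mu_{d'}$-torsor.

The group $\mu_{d'}$ acts on the family by scaling $u$ and all the $y_i$. So in characteristic $p$, the sheaf $V_d$ is the pullback under $u\mapsto u^{d'}$ of a symplectic sheaf $V'$ with $\Sw_0(V')=1$. The subgroup $\SL_2$ is its own normalizer in $\Sp_{d-1}$. In the second case we would thus have, geometrically, $V'=\Sym^{d-2}E$ for a lisse sheaf $E$ with values in $\SL_2$.

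As $p$ is odd, wild inertia at $0$ acts on $E$ by a sum $\chi\oplus\chi^{-1}$ of characters of $p$-power order. They are nontrivial because $V'$ is wild. Their common break is $\Sw_0(E)/2\geq1/2$, and $\chi^i$ has the same break whenever $p\nmid i$. The characters occurring in $V'$ are the $\chi^i$ with $i$ odd and $|i|\leq d-2$. These integers $i$ represent the nonzero classes modulo $d$, so $d-d/p$ of them are prime to $p$. Hence
\[
1=\Sw_0(V')\geq\tfrac12\Bigl(d-\frac dp\Bigr)\geq\frac d3>1,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Lemmas \ref{Hypersurface} and \ref{Dwork}, $j_*V_d(-1)$ is a Lefschetz sheaf of weight $d$. Let $\cC$ be the normalization of $\PP^1_\cO$ in $C$, which is a model after enlarging $K$. By Proposition \ref{SymPure}, the sheaf $j_*f^*\Sym^kV_d$ is admissible of weight $k(d-2)$, and it is pure at all points not lying over $\infty$. At the points over $\infty$ it is pure by Proposition \ref{TamePure}, applied to $\cS=\PP^1_\cO\setminus\{u^d=d^d\}$ and $D=\{\infty\}$. The theorem follows from Lemma \ref{Localization}.
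\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} A.~Beilinson and J.~Bernstein, A proof of Jantzen conjectures, \emph{Adv. Soviet Math.} 16, Part 1 (1993), 1--50.

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, Formal and rigid geometry IV. The reduced fibre theorem, \emph{Invent. Math.} 119 (1995), 361--398.

\bibitem{Carayol} H.~Carayol, Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert, \emph{Ann. Sci. \'Ecole Norm. Sup.} 19 (1986), 409--468.

\bibitem{WeilII} P.~Deligne, La conjecture de Weil II, \emph{Publ. Math. IH\'ES} 52 (1980), 137--252.

\bibitem{EK} H.~Esnault and M.~Kerz, Semi-stable Lefschetz pencils, preprint, 2023.

\bibitem{FSY} J.~Fres\'an, C.~Sabbah and J.-D.~Yu, Hodge theory of Kloosterman connections, \emph{Duke Math. J.} 171 (2022), 1649--1747.

\bibitem{SGA1} A.~Grothendieck et al., \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224.

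\bibitem{SGA7} A.~Grothendieck, P.~Deligne, N.~Katz et al., \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7)}, Lecture Notes in Math. 288, 340.

\bibitem{HZ} D.~Hansen and B.~Zavyalov, Arithmetic properties of $\ell$-adic \'etale cohomology and nearby cycles of rigid-analytic spaces, arXiv:2301.01800.

\bibitem{HST} M.~Harris, N.~Shepherd-Barron and R.~Taylor, A family of Calabi--Yau varieties and potential automorphy, \emph{Ann. of Math.} 171 (2010), 779--813.

\bibitem{Huber} R.~Huber, A comparison theorem for $\ell$-adic cohomology, \emph{Compositio Math.} 112 (1998), 217--235.

\bibitem{Illusie} L.~Illusie, Autour du th\'eor\`eme de monodromie locale, \emph{Ast\'erisque} 223 (1994), 9--57.

\bibitem{Ito} T.~Ito, Weight-monodromy conjecture for $p$-adically uniformized varieties, \emph{Invent. Math.} 159 (2005), 607--656.

\bibitem{KatzGKM} N.~Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Studies 116, 1988.

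\bibitem{KatzRigid} N.~Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139, 1996.

\bibitem{MK} N.~Mohan Kumar, On two conjectures about polynomial rings, \emph{Invent. Math.} 46 (1978), 225--236.

\bibitem{RZ} M.~Rapoport and Th.~Zink, \"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik, \emph{Invent. Math.} 68 (1982), 21--101.

\bibitem{Saito} M.~Saito, Monodromy filtration and positivity, preprint, 2000.

\bibitem{SchLK} P.~Scholze, The Langlands--Kottwitz approach for the modular curve, \emph{Int. Math. Res. Not.} 2011, 3368--3425.

\bibitem{SchPerf} P.~Scholze, Perfectoid spaces, \emph{Publ. Math. IH\'ES} 116 (2012), 245--313.

\bibitem{Wear} P.~Wear, Perfectoid covers of abelian varieties and the weight-monodromy conjecture, arXiv:2303.05610.

\end{thebibliography}

\end{document}
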